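\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[width=15cm,height=22cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\step}[2]{\medskip\noindent\emph{\textbf{Step #1.} #2}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
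\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\Ran}{\operatorname{Ran}}

\title{Small-time local control of a Schrödinger equation: \\ a complete quadratic classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider a one-dimensional bilinear Schrödinger equation with one scalar control and Neumann or Dirichlet boundary conditions.
Its linearization at the ground state may lose any set of modes, and no lower bound is imposed on the other coupling coefficients.
For every dipole moment, we give a necessary and sufficient condition for small-time local controllability (STLC) with a square-root cost.
Outside an explicit class of infinite codimension, we deduce a characterization of STLC itself.
This extends a dichotomy of Beauchard, Marbach and Perrin, which concerns a single lost mode.
In particular, a particle in a box under a uniform electric field, for which every other mode is lost, is STLC up to a global phase.

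The positive result comes from two properties of the second-order expansion: its image is dense, and its differential at a suitable control has a range of finite codimension.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\bigskip
\noindent\textbf{MSC classes:} 93B05, 93C20, 35Q41

\section{Introduction}

This article deals with the bilinear Schrödinger equation
\begin{equation}
\label{eq:psi}
\begin{cases}
i \partial_t \psi(t,x) = A \psi(t,x) - u(t) \mu(x) \psi(t,x) & \quad t \in (0,T), \quad x \in (0,1), \\
\psi(0,x) = \varphi_0(x) & \quad x \in (0,1).
\end{cases}
\end{equation}
Here $A$ is the Neumann or the Dirichlet Laplacian, $\varphi_0$ is its ground state, $u$ is a real scalar control and $\mu$ is a given real dipole moment.
An affine $\mu$ describes a charged particle in a box under a uniform electric field, or a particle in an accelerated box \cite{Rouchon}.

Beauchard, Marbach and Perrin \cite{BMP} settled the small-time local controllability of the Neumann problem when the linearized system loses one mode and controls all the others exactly.
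Affine moments, which lose infinitely many modes, are outside this framework.
Our aim is to remove the restriction on the lost modes as well as the one on the remaining modes.

\subsection{Notations and well-posedness}

The two following settings are treated together.
\begin{itemize}
\item[(N)] \emph{Neumann.} We set $s := 2$, $A := -\partial_x^2$, $\lambda_j := \pi^2 j^2$, $\varphi_0 := 1$, $\varphi_j := \sqrt{2} \cos(j \pi x)$ for $j \geq 1$, and $X := \{ f \in H^2((0,1);\C) ;\ f' = 0 \text{ at } x = 0,1 \}$.
\item[(D)] \emph{Dirichlet.} We set $s := 3$, $A := -\partial_x^2 - \pi^2$, $\lambda_j := \pi^2 j(j+2)$, $\varphi_j := \sqrt{2} \sin((j+1)\pi x)$ for $j \geq 0$, and $X := \{ f \in H^3((0,1);\C) ;\ f = f'' = 0 \text{ at } x = 0,1 \}$.
\end{itemize}
The shift in (D) only serves to make the ground state stationary.
In both cases, $(\varphi_j)_{j \in \N}$ is an orthonormal basis of $L^2((0,1);\C)$ and $A \varphi_j = \lambda_j \varphi_j$.
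We write $\jb{f,g} := \int_0^1 f \bar{g}$ and $\jb{\xi} := 1 + |\xi|$, and we use the norm $\|f\|_X^2 := \sum_j \jb{j}^{2s} |\jb{f,\varphi_j}|^2$, which is equivalent on $X$ to the $H^s$ norm.
The unit sphere of $L^2$ is denoted by $\sphere$.

Throughout, $\mu \in H^s((0,1);\R)$.
For $u \in L^2((0,T);\R)$, system \eqref{eq:psi} has a unique mild solution $\psi \in C^0([0,T]; X \cap \sphere)$, see \cite[Proposition 2]{BL} and \cite[Proposition 1.1]{BMP}.
We set
\begin{equation}
\mu_{jk} := \jb{\mu \varphi_k, \varphi_j}, \qquad m_j := \mu_{j0}, \qquad \cK := \{ k \in \N ;\ m_k = 0 \}.
\end{equation}
The elements of $\cK$ are the modes lost by the linearized system.

\subsection{Main results}

The first notion below is the one of \cite[Definition 1.2]{BMP}.
The second one is stronger, and expresses that controllability is achieved at order at most two.

\begin{definition}
System \eqref{eq:psi} is \emph{STLC} if, for all $T, \eps > 0$, each $\psi^* \in X \cap \sphere$ close enough to $\varphi_0$ in $X$ equals $\psi(T)$ for some real control with $\|u\|_{L^2(0,T)} \leq \eps$.

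It is \emph{STLC with square-root cost} if, for all $T > 0$, there is $C_T > 0$ such that each $\psi^* \in X \cap \sphere$ close enough to $\varphi_0$ equals $\psi(T)$ for some real control with $\|u\|_{L^2(0,T)} \leq C_T \|\psi^* - \varphi_0\|_X^{1/2}$.
\end{definition}

We begin with the statement which is easiest to apply.

\begin{theorem}
\label{thm:main}
In setting (N) or (D), assume that at least one of the following properties holds:
\begin{itemize}
\item[(a)] $|\mu'(0)| \neq |\mu'(1)|$;
\item[(b)] $\cK$ contains no odd integer;
\item[(c)] the sequence $j^{8-s} m_j$ is unbounded along the even integers and along the odd integers.
\end{itemize}
Then system \eqref{eq:psi} is STLC if and only if
\begin{equation}
\label{eq:criterion}
(\mu'(0), \mu'(1)) \neq (0,0)
\qquad \text{and} \qquad
\forall k \in \cK, \quad \jb{(\mu')^2 \varphi_0, \varphi_k} = 0.
\end{equation}
\end{theorem}

\begin{remark}
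The dichotomy of \cite[Theorem 1.5]{BMP} is the case of setting (N) where $\cK = \{k\}$ and $\inf_{j \neq k} \jb{j}^2 |m_j| > 0$.
This lower bound implies (a), which implies (c), by \eqref{eq:asympt} below.
Property (c) can only fail if one of the functions $(\mu(x) \pm \mu(1-x)) \varphi_0(x)$ lies in $D(A^2)$.
Hence Theorem~\ref{thm:main} covers every $\mu \in H^s$ outside two subspaces of infinite codimension.

The statement has content even when $\cK = \emptyset$.
It then says that STLC holds as soon as $(\mu'(0),\mu'(1)) \neq (0,0)$, without the lower bound on $|m_j|$ required by the linear test \cite{BL}.
\end{remark}

Some assumption is needed in Theorem~\ref{thm:main}: the moment $\mu(x) = (x - \frac12)^2$ satisfies \eqref{eq:criterion}, but the state then remains symmetric about $x = \frac12$.
To obtain a statement valid for every $\mu$, we set
\begin{equation}
\label{eq:akn}
c_j^k := m_j \mu_{jk}
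\qquad \text{and} \qquad
a_k^n := \sum_{j \in \N} c_j^k \, \lambda_j^{n-1} (\lambda_j - \lambda_k)^{n-1} \Big( \lambda_j - \frac{\lambda_k}{2} \Big).
\end{equation}
These are the drift coefficients of \cite{BouQuad} and \cite[Appendix A]{BMP}.
The series converges absolutely when $c_j^k = O(j^{-4n})$ as $j \to \infty$.
This is always so for $n = 1$, and $a_k^1 = \jb{(\mu')^2 \varphi_0, \varphi_k}$ (see Lemma~\ref{lem:coef}).
For $S \subset \N$, let $\PP_S$ be the orthogonal projection on the modes $(\varphi_j)_{j \in S}$.

\begin{theorem}
\label{thm:classification}
In setting (N) or (D), let $\mu \in H^s((0,1);\R)$ be arbitrary.
System \eqref{eq:psi} is STLC with square-root cost if and only if the three following conditions hold:
\begin{itemize}
\item[(C1)] $(\mu'(0), \mu'(1)) \neq (0,0)$;
\item[(C2)] $a_k^n = 0$ for all $k \in \cK$ and $n \geq 1$ such that $c_j^k = O(j^{-4n})$ as $j \to \infty$;
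\item[(C3)] for all $k \in \cK$, one has $c_j^k \neq 0$ for infinitely many $j$.
\end{itemize}
In this case, for every $T > 0$ and every (possibly empty) $S \subset \N$ such that $\inf_{j \in S} \jb{j}^s |m_j| > 0$, the targets $\psi^* \in X \cap \sphere$ close to $\varphi_0$ are reached at time $T$ with
\begin{equation}
\label{eq:cost}
\|u\|_{L^2} \leq C_{T,S} \left( \|\PP_S (\psi^* - \varphi_0)\|_X + \|\PP_{\N \setminus S} (\psi^* - \varphi_0)\|_X^{1/2} \right).
\end{equation}
\end{theorem}

For the physical model, we obtain the following result.

\begin{corollary}
\label{cor:field}
In setting (N) or (D), system \eqref{eq:psi} with $\mu(x) = x$ is STLC with square-root cost.
For $\mu(x) = x - \frac12$, any $T > 0$ and any $\psi^* \in X \cap \sphere$ close enough to $\varphi_0$, there exist a control $u$ and $\vartheta \in \R$ such that
\begin{equation}
\psi(T) = e^{i\vartheta} \psi^* \qquad \text{and} \qquad \|u\|_{L^2} + |\vartheta| \leq C_T \|\psi^* - \varphi_0\|_X^{1/2}.
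\end{equation}
\end{corollary}

For $\mu(x) = x - \frac12$, the system is known not to be STLC \cite{Coron,BMo,BMP}.
Corollary~\ref{cor:field} shows that this failure concerns the global phase only.

\begin{remark}
We leave one case open.
If (b) and (c) fail, \eqref{eq:criterion} holds, and (C2) or (C3) fails, then a square-root cost is impossible, but we do not decide whether terms of higher order yield STLC with a worse cost, as in \cite{BouCubic}.
Also, unlike \cite[Theorem 1.9]{BMP}, we give no estimate on the primitive of $u$ that is explicit in $T$.
\end{remark}

\subsection{Heuristic and comparison with previous results}

\subsubsection{Quadratic obstructions}

For scalar-input ODEs, the quadratic order never restores a lost direction in small time \cite{BM18}.
For \eqref{eq:psi}, the first obstruction is due to Coron \cite{Coron}.
Its general form, recalled below, is \cite[Theorem 3]{BMo} in setting (D) and \cite[Theorem 1.5, item 1]{BMP} in setting (N).

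\begin{proposition}
\label{p:known}
If $a_k^1 \neq 0$ for some $k \in \cK$, then system \eqref{eq:psi} is not STLC.
\end{proposition}

We use this result only for the necessity part of Theorem~\ref{thm:main}, which is therefore not new.
Drifts governed by $a_k^n$ with $n \geq 2$ are obtained in \cite{BouQuad} and \cite[Theorem A.1]{BMP}, under assumptions implying $\sum_j j^{4n} |c_j^k| < \infty$.
Theorem~\ref{thm:classification} shows that the exact threshold for such a drift at the quadratic order is $c_j^k = O(j^{-4n})$.

\subsubsection{Positive results}

Consider first setting (D).
For affine $\mu$, Beauchard \cite{Beauchard} proved local controllability in $H^7$ and in large time, by the return method and a Nash--Moser theorem.
Beauchard and Morancey \cite{BMo} obtained large-time controllability in $X$ under (a).
When $|\mu'(0)| = |\mu'(1)| \neq 0$, they controlled in large time a projection of the state which omits infinitely many modes.
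They also asked whether their obstruction persists when $a_k^1 = 0$; Theorem~\ref{thm:main} shows that in general it does not.
In small time, one lost direction is recovered by a cubic term in \cite{BouCubic}, and by a quadratic term with two controls in \cite{Gherdaoui}.

With a scalar control, small-time recovery at the quadratic order was discovered in \cite{BM20}, for parabolic equations whose nonlinearities are built for this purpose.
One of these examples has infinitely many lost directions.
The closest work to ours is \cite{BMP}.
The recent small-time global results \cite{BDR,Nersesyan} on the circle use several controls, and their local step is a linear test.

\subsubsection{An intuition of the positive result}

Take $u = \alpha(t) e^{-i\lambda_J t} + \bar{\alpha}(t) e^{i\lambda_J t}$ with $J \gg 1$.
If one keeps only the transitions $0 \to J \to k$, the first two orders reduce, up to constants, to the prototype
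\begin{equation}
\dot{z} = \alpha, \qquad \dot{y}_k = \bar{\alpha} z \, e^{i\lambda_k t} \quad (k \in \cK).
\end{equation}
Its control $\alpha$ is complex.
For $z = e^{i\vartheta(t)}$, one has $\bar{\alpha} z = -i \dot{\vartheta}$, where $\dot{\vartheta}$ is an arbitrary real function.
Thus all the $y_k$ can be prescribed at once by solving a linear moment problem.
Condition (C2) is what allows us to neglect the other transitions.

This only gives approximate controllability of the second-order system.
To make it exact, we linearize around a nonzero control whose first-order effect vanishes at the final time.
In the meantime, this control breaks the symmetry between the two boundary points, and all high modes become controllable at the optimal rate.

\subsubsection{Contributions and borrowed ideas}

The use of a high-frequency carrier near an eigenvalue, the correction of its moments and the concatenation of such controls come from \cite[Section 4]{BMP}.
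Lemma~\ref{lem:ipp} is a version of the integrations by parts of \cite{BMo,BouQuad}.
Deducing local surjectivity from a regular zero of the second differential is the classical $2$-regularity argument \cite{Avakov,AK}.
The mollifiers \eqref{eq:rhoJ} are Ehrenpreis-type cut-offs (see \cite[Chapter 1]{Hormander}).
The new ingredients are:
\begin{itemize}
\item a selection of resonant frequencies which needs no lower bound on the coefficients (Lemma~\ref{lem:freq});
\item a construction of controls acting on infinitely many lost modes simultaneously, with convergence in $X$ (Proposition~\ref{p:approx});
\item the passage from density to exactness, although the range of the linearized system may be non-closed and of infinite codimension (Propositions~\ref{p:codim} and~\ref{p:zero}).
\end{itemize}

\subsection{Plan of the paper}

Section~\ref{sec:quad} collects identities and estimates for the quadratic term.
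Conditions (C1)--(C3) are shown to be necessary in Section~\ref{sec:negative} and sufficient in Section~\ref{sec:positive}.
Theorem~\ref{thm:main} and Corollary~\ref{cor:field} are deduced in Section~\ref{sec:consequences}.

\subsection{Notations}

An \emph{interval} is a nonempty bounded open subinterval of $(0,\infty)$.
Functions of time are extended by zero to $\R$.
Our sign convention for the Fourier transform is
\begin{equation}
\widehat{f}(\xi) := \int_\R f(t) e^{+i\xi t} \dd t .
\end{equation}
We use the real Hilbert spaces $Y := \{ y \in X ;\ \Re \jb{y,\varphi_0} = 0 \}$ and $Y_S := \PP_S Y$.
The constants hidden in $\lesssim$ may depend on $\mu$ and on the objects fixed beforehand, but not on the running indices.
We often use that $\pi j \leq \lambda_j^{1/2} \leq \pi \jb{j}$ and
\begin{equation}
\label{eq:gap}
|\lambda_j - \lambda_k| \geq |j-k| \, (\jb{j} + \jb{k}).
\end{equation}

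\section{Study of the quadratic form}
\label{sec:quad}

\subsection{The coupling coefficients}

Let $\beta_j := (-1)^j \mu'(1) - \mu'(0)$.
Condition (C1) means that $\beta_j \neq 0$ for at least one parity of $j$.

\begin{lemma}
\label{lem:coef}
There exist continuous linear forms $\ell_j$ on $X$, depending only on the parity of $j$, and numbers $0 < \kappa_k \lesssim \jb{k}^{s-2}$ such that, for all $f \in X$,
\begin{equation}
\label{eq:ell}
\sum_{j \in \N} \big| \jb{j}^s \jb{\mu f, \varphi_j} - \ell_j(f) \big|^2 \lesssim \|f\|_X^2
\qquad \text{and} \qquad
\ell_j(\varphi_k) = \kappa_k \beta_{j+k}.
\end{equation}
Moreover, with $\Lambda(j,k) := \{ l \in \N ;\ |l-j| \leq k, \ l \equiv j+k \bmod 2 \}$,
\begin{equation}
\label{eq:mujk}
|\mu_{jk}| \lesssim \jb{j-k}^{-2}
\qquad \text{and} \qquad
|\mu_{jk}| \leq \sum_{l \in \Lambda(j,k)} |m_l|.
\end{equation}
Finally, $a_k^1 = \jb{(\mu')^2 \varphi_0, \varphi_k}$.
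\end{lemma}

\begin{proof}
Let $g := \mu f$.
In setting (N), $g' = \mu' f$ at the boundary, so that, for $j \geq 1$,
\[
(j\pi)^2 \jb{g,\varphi_j} = \sqrt{2} \big( (-1)^j \mu'(1) f(1) - \mu'(0) f(0) \big) - \jb{g'', \varphi_j}.
\]
In setting (D), $g = 0$ and $g'' = 2\mu' f'$ at the boundary, so that
\[
((j+1)\pi)^3 \jb{g,\varphi_j} = 2\sqrt{2} \big( (-1)^{j+1} \mu'(1) f'(1) - \mu'(0) f'(0) \big) - \jb{g''', \sqrt{2} \cos((j+1)\pi x)}.
\]
Define $\pi^s \ell_j(f)$ as the boundary term.
Bessel's inequality gives \eqref{eq:ell}, with $\kappa_k = \sqrt{2} \varphi_k(0) / \pi^2$ in (N) and $\kappa_k = 2\sqrt{2} \varphi_k'(0) / \pi^3$ in (D).

The product $\varphi_j \varphi_k$ is a combination, with bounded coefficients, of two cosines of frequencies at least $|j-k|\pi$.
Since $\mu \in H^2$, the first bound in \eqref{eq:mujk} follows.
For the second one, in setting (N), $\varphi_j \varphi_k$ is a combination of $\varphi_0 \varphi_{|j-k|}$ and $\varphi_0 \varphi_{j+k}$ with coefficients in $[0,1]$.
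In setting (D), $\varphi_j \varphi_k = \varphi_0 (\varphi_{|j-k|} + \varphi_{|j-k|+2} + \dots + \varphi_{j+k})$.

Last, write $-\varphi_j'' = \tilde{\lambda}_j \varphi_j$.
As $\mu\varphi_0$ and $\mu\varphi_k$ belong to the form domain of $A$,
\[
a_k^1 = \int_0^1 (\mu\varphi_0)' (\mu\varphi_k)' - \frac{\tilde{\lambda}_0 + \tilde{\lambda}_k}{2} \int_0^1 \mu^2 \varphi_0 \varphi_k .
\]
Now $(\mu\varphi_0)' (\mu\varphi_k)' = (\mu')^2 \varphi_0 \varphi_k + \frac12 (\mu^2 \varphi_0)' \varphi_k' + \frac12 (\mu^2 \varphi_k)' \varphi_0'$, and we integrate the last two terms by parts.
\end{proof}

In particular, $|m_j| \lesssim \jb{j}^{-s}$ and, for each fixed $k$,
\begin{equation}
\label{eq:asympt}
\big( \jb{j}^s \mu_{jk} - \kappa_k \beta_{j+k} \big)_{j \in \N} \in \ell^2 .
\end{equation}

\subsection{Moment problems and power-series expansion}

Let $\cM u := (\widehat{u}(\lambda_j))_{j \in \N}$.
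The next statement is the classical consequence of the Ingham--Haraux inequalities and of $\lambda_{j+1} - \lambda_j \to \infty$, see \cite[Appendix B]{BL}.

\begin{proposition}
\label{p:moments}
For every interval $I$, the map $\cM$ is bounded from $L^2(I;\C)$ to $\ell^2$.
There is a bounded $\R$-linear map $\cM_I^{-1} : \{ d \in \ell^2 ;\ d_0 \in \R \} \to L^2(I;\R)$ such that $\cM \cM_I^{-1} = \mathrm{Id}$.
\end{proposition}

Let $0 \leq t < t' \leq T$ and $f \in C^0([0,T];X)$.
Using \eqref{eq:ell}, the boundedness of $\cM$ for the terms $u \, \ell_j(f)$ and Minkowski's inequality for the remainder, we recover the smoothing estimate of \cite{BL}:
\[
\Big\| \int_t^{t'} u(\tau) e^{i\tau A} \mu f(\tau) \dd\tau \Big\|_X \leq C_T \|u\|_{L^2(t,t')} \|f\|_{L^\infty X}.
\]
Iterating Duhamel's formula, we obtain, for small $u \in L^2((0,T);\R)$,
\begin{equation}
\label{eq:series}
F(u) := e^{iTA} \psi(T) = \varphi_0 + \sum_{n \geq 1} F_n(u),
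\end{equation}
where $F_n$ is the diagonal of an $n$-linear map with values in $X$ and norm at most $C_T^n$.
We set $L := F_1$, $Q := F_2$ and $Q_k := \jb{Q, \varphi_k}$.
The first-order term of the state is
\begin{equation}
\label{eq:psi1}
\psi_1(t;u) = i \sum_{j \in \N} m_j \Big( \int_0^t u(\tau) e^{-i\lambda_j(t-\tau)} \dd\tau \Big) \varphi_j ,
\end{equation}
and
\begin{equation}
\label{eq:LQ}
Lu = i \sum_{j \in \N} m_j \widehat{u}(\lambda_j) \varphi_j \in Y,
\qquad
Q(u) = i \int u(t) e^{itA} \mu \psi_1(t;u) \dd t .
\end{equation}
These expressions do not depend on $T$, as long as $u$ is supported in $[0,T]$.
For compactly supported $f, g \in L^2(\R;\C)$, we introduce the $\C$-bilinear forms
\begin{equation}
B(f,g;\lambda,\omega) := \iint_{\tau < t} f(t) g(\tau) e^{i\lambda t} e^{-i\omega(t-\tau)} \dd\tau \dd t ,
\end{equation}
so that
\begin{equation}
\label{eq:Qk}
Q_k(u) = - \sum_{j \in \N} c_j^k B(u,u;\lambda_k,\lambda_j).
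\end{equation}
For an interval $I$, let $\cN_I := \{ u \in L^2(I;\R) ;\ \cM u = 0 \}$.

\begin{lemma}
\label{lem:concat}
One has $Q(\cN_I) \subset Y$.
If $I, I'$ are disjoint intervals, $u \in \cN_I$ and $v \in \cN_{I'}$, then
\begin{equation}
Q(u+v) = Q(u) + Q(v) \qquad \text{and} \qquad DQ(u) v = 0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:Qk}, $\Re Q_0(u) = -\frac12 \sum_j m_j^2 |\widehat{u}(\lambda_j)|^2$, which vanishes on $\cN_I$.
By \eqref{eq:psi1}, $\psi_1(\cdot;u)$ vanishes outside $I$ and $\psi_1(\cdot;v)$ vanishes outside $I'$.
So the cross terms in \eqref{eq:LQ} are zero.
\end{proof}

\subsection{Integration by parts}

In this paragraph, $k$ is fixed and $\nu_j := \lambda_j - \lambda_k/2$.
Since $a_k^q = \sum_j c_j^k \nu_j (\nu_j^2 - \lambda_k^2/4)^{q-1}$, we have the following fact.
If $c_j^k = O(j^{-4n})$ and $a_k^q = 0$ for $1 \leq q < n$, then
\begin{equation}
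\label{eq:odd}
\sum_{j \in \N} c_j^k R(\nu_j) = \varrho \, a_k^n
\quad \text{for every odd polynomial } R(\nu) = \varrho \, \nu^{2n-1} + \text{lower terms}.
\end{equation}

\begin{lemma}
\label{lem:ipp}
Let $n \geq 1$ be such that $c_j^k = O(j^{-4n})$ and $a_k^q = 0$ for $1 \leq q < n$.
Let $p$ be a complex polynomial of degree $n$, with leading coefficient $\varrho$.
If a control is of the form $u = p(\partial_t) w$, with $w \in H^n(\R;\C)$ compactly supported, then
\begin{equation}
\label{eq:ipp}
Q_k(u) = - i \varrho^2 a_k^n \int w(t)^2 e^{i\lambda_k t} \dd t - \sum_{j \in \N} c_j^k \, p(-i\lambda_j) \, p(i\lambda_j - i\lambda_k) \, B(w,w;\lambda_k,\lambda_j).
\end{equation}
\end{lemma}

\begin{proof}
Let $h_w(\sigma) := \int w(t + \frac{\sigma}{2}) w(t - \frac{\sigma}{2}) e^{i\lambda_k t} \dd t$.
This function is even and compactly supported, and
\[
B(w,w;\lambda_k,\lambda_j) = \int_0^\infty h_w(\sigma) e^{-i\nu_j \sigma} \dd\sigma,
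\qquad
\widehat{h_w}(\xi) = \widehat{w}\big(\tfrac{\lambda_k}{2} + \xi\big) \, \widehat{w}\big(\tfrac{\lambda_k}{2} - \xi\big).
\]
Hence $h_w \in C^{2n}$ and $h_u = P(i\partial_\sigma) h_w$, where $P(\xi) := p(-i\frac{\lambda_k}{2} - i\xi) \, p(-i\frac{\lambda_k}{2} + i\xi)$ is even, with leading term $\varrho^2 \xi^{2n}$.
For an even $h \in C^2_c(\R)$, one has $h'(0) = 0$, so that
\[
\int_0^\infty (-h'')(\sigma) e^{-i\nu\sigma} \dd\sigma = i\nu h(0) + \nu^2 \int_0^\infty h(\sigma) e^{-i\nu\sigma} \dd\sigma .
\]
Iterating, $B(u,u;\lambda_k,\lambda_j) = P(\nu_j) B(w,w;\lambda_k,\lambda_j) + R(\nu_j)$, where $R$ is an odd polynomial independent of $j$, of the form $i \varrho^2 h_w(0) \nu^{2n-1} + \text{lower terms}$.
We conclude by \eqref{eq:Qk} and \eqref{eq:odd}.
\end{proof}

The next lemma limits the decay of $c_j^k$ when all the $a_k^n$ vanish.

\begin{lemma}
\label{lem:unique}
Assume that $c_j^k = O(M^{-j})$ for every $M \geq 1$, and that $a_k^n = 0$ for every $n \geq 1$.
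Then $c_J^k = 0$ for every $J > k$.
\end{lemma}

\begin{proof}
Fix $J > k$.
Since $\nu_J > \lambda_k/2$ and $\nu_l \geq -\lambda_k/2$, one has $\nu_l^2 \neq \nu_J^2$ for $l \neq J$.
For $n \geq J$, we apply \eqref{eq:odd} to
\[
R_n(\nu) := \nu \prod_{l \leq n, \ l \neq J} \frac{\nu^2 - \nu_l^2}{\nu_J^2 - \nu_l^2},
\qquad \text{which gives} \qquad
c_J^k \nu_J = - \sum_{j > n} c_j^k R_n(\nu_j).
\]
For $\nu = \nu_j$ with $j > n$, the factor of index $l$ is bounded by $C \jb{j}^4 / \jb{l}^4$, where $C = C(k,J) \geq 1$.
Since $\prod_{l=0}^j \jb{j}/\jb{l} \leq e^{j+1}$, we get $|R_n(\nu_j)| \leq |\nu_j| (Ce^4)^{j+1}$.
So the last sum tends to $0$ as $n \to \infty$.
\end{proof}

\subsection{Estimates of the bilinear forms}

The first estimate will serve for the negative result, and the second one for the positive result.

\begin{lemma}
\label{lem:short}
There exists $C > 0$ such that, for all $T \in (0,1]$, $\lambda \in \R$ and $w \in L^2((0,T);\C)$,
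\begin{equation}
\sum_{j \in \N} |B(w,w;\lambda,\lambda_j)| \leq C \sqrt{T} \, \|w\|_{L^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Set $f(t) := w(t) e^{i\lambda t + t/T}$ and $g(t) := w(t) e^{-t/T}$.
Then $B(w,w;\lambda,\lambda_j)$ is the integral of $f$ against the convolution of $g$ with $\mathbf{1}_{\sigma > 0} \, e^{-(i\lambda_j + 1/T)\sigma}$.
By Plancherel's formula,
\[
|B(w,w;\lambda,\lambda_j)| \leq \frac{1}{2\pi} \int_\R \frac{|\widehat{f}(-\xi)| \, |\widehat{g}(\xi)|}{|1/T + i(\lambda_j - \xi)|} \dd\xi .
\]
If $\lambda_l$ is an eigenvalue closest to $\xi$, then $|\lambda_j - \xi| \geq \frac12 |\lambda_j - \lambda_l| \geq \frac12 (j-l)^2$.
Hence, uniformly in $\xi$, $\sum_j |1/T + i(\lambda_j - \xi)|^{-1} \leq C \sum_{q \geq 0} (1/T + q^2)^{-1} \leq C' \sqrt{T}$.
The Cauchy--Schwarz inequality concludes.
\end{proof}

\begin{lemma}
\label{lem:off}
Let $I$ be an interval, $f, g \in C^\infty_c(I;\C)$ and $\Gamma(\lambda) := \int_\R \jb{\xi}^2 |\widehat{g}(\xi)| |\widehat{f}(\lambda - \xi)| \dd\xi$.
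Then $|\widehat{fg}(\lambda)| \leq \Gamma(\lambda)$ and, with a constant depending only on $I$,
\begin{equation}
|B(f,g;\lambda,\omega)| \leq \frac{C \, \Gamma(\lambda)}{\jb{\omega}} \quad (\omega \in \R),
\qquad
\Big| B(f,g;\lambda,\omega) - \frac{\widehat{fg}(\lambda)}{i\omega} \Big| \leq \frac{C \, \Gamma(\lambda)}{\omega^2} \quad (\omega \neq 0).
\end{equation}
\end{lemma}

\begin{proof}
One has $B(f,g;\lambda,\omega) = \int_0^\infty h(\sigma) e^{-i\omega\sigma} \dd\sigma$, where
\[
h(\sigma) := \int f(t) g(t-\sigma) e^{i\lambda t} \dd t = \frac{1}{2\pi} \int \widehat{g}(\xi) \widehat{f}(\lambda - \xi) e^{i\xi\sigma} \dd\xi .
\]
The functions $h, h', h''$ are bounded by $\Gamma(\lambda)$ and vanish for $\sigma \geq |I|$, and $h(0) = \widehat{fg}(\lambda)$.
It remains to integrate by parts at most twice.
\end{proof}

\section{Proof of the negative result}
\label{sec:negative}

We prove that conditions (C1)--(C3) of Theorem~\ref{thm:classification} are necessary.

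\subsection{The boundary condition}

\begin{lemma}
\label{lem:BMS}
If (C1) fails, then system \eqref{eq:psi} is not STLC.
\end{lemma}

\begin{proof}
In this case $\ell_j = 0$, so the multiplication by $\mu$ is bounded on $X$ by \eqref{eq:ell}.
For a bilinear system with a bounded control operator, the states reachable with $L^2$ controls lie in a countable union of compact sets \cite[Theorem 3.6]{BMS}.
By Baire's theorem, such a union has empty interior in the infinite-dimensional manifold $X \cap \sphere$.
\end{proof}

\subsection{Sign of the quadratic form}

\begin{proposition}
\label{p:sign}
Assume (C1), and let $k \in \cK$ be an index for which (C2) or (C3) fails.
There exist $T > 0$ and $\eta \in \{ \pm 1 \}$ such that no $u \in L^2((0,T);\R)$ satisfies $Lu = 0$ and $Q_k(u) = i\eta$.
\end{proposition}

\begin{proof}
By (C1) and \eqref{eq:asympt}, $\N \setminus \cK$ is infinite.
Given a subset $S \subset \N \setminus \cK$ with $n \geq 1$ elements, let $p(x) := \prod_{j \in S} (x + i\lambda_j)$.
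The solution of $p(\partial_t) w = u$ which vanishes for $t \leq 0$ is
\[
w(t) = \sum_{j \in S} \frac{1}{p'(-i\lambda_j)} \int_0^t e^{-i\lambda_j(t-\tau)} u(\tau) \dd\tau .
\]
If $Lu = 0$, then $\widehat{u}(\lambda_j) = 0$ for $j \in S$, so $w \in H^n(\R)$ is supported in $[0,T]$.

\step{1}{Case where (C2) fails.}
Let $n$ be the smallest integer for which it fails, and fix any $S$ with $n$ elements.
Let $T \leq 1$.
Integrating $p(\partial_t) w = u$ $n$ times shows that $w$ differs from the $n$-th primitive of $u$, which is real, by $O(T) \|w\|_{L^2}$ in $L^2(0,T)$.
Thus $\|\Im w\|_{L^2} = O(T) \|w\|_{L^2}$ and $\int w^2 e^{i\lambda_k t} = (1 + O(T)) \|w\|_{L^2}^2$.
The coefficients of the sum in \eqref{eq:ipp} are bounded, because $c_j^k = O(j^{-4n})$.
Lemma~\ref{lem:short} yields, with a constant independent of $T$ and $u$,
\begin{equation}
\big| Q_k(u) + i a_k^n \|w\|_{L^2}^2 \big| \leq C \sqrt{T} \|w\|_{L^2}^2 .
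\end{equation}
It suffices to take $C\sqrt{T} < |a_k^n|$ and $\eta := \operatorname{sgn} a_k^n$.

\step{2}{Case where (C2) holds for $k$ and (C3) fails.}
Then all the $a_k^n$ vanish.
We choose $S$ containing the finite set $\{ j ;\ c_j^k \neq 0 \} \subset \N \setminus \cK$.
Every term in \eqref{eq:ipp} vanishes, so $Q_k(u) = 0$.
\end{proof}

\subsection{Conclusion of the proof}

Assume that \eqref{eq:psi} is STLC with square-root cost.
By Lemma~\ref{lem:BMS}, (C1) holds.
Let $k \in \cK$, $T > 0$ and $\eta = \pm 1$.
For small $\eps > 0$, there are controls $v_\eps$, bounded in $L^2(0,T)$, such that
\[
F(\eps v_\eps) = \sqrt{1 - \eps^4} \, \varphi_0 + i \eta \eps^2 \varphi_k .
\]
By \eqref{eq:series}, $\eps L v_\eps + \eps^2 Q(v_\eps) = i\eta\eps^2 \varphi_k + O(\eps^3)$.
Hence $L v_\eps \to 0$ and, since $m_k = 0$, $Q_k(v_\eps) \to i\eta$.
The form $Q_k$ has a bounded kernel, so it is sequentially weakly continuous on $L^2(0,T)$.
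A weak limit point $v$ of $v_\eps$ thus satisfies $Lv = 0$ and $Q_k(v) = i\eta$.
By Proposition~\ref{p:sign}, (C2) and (C3) hold. \qed

\section{Proof of the positive result}
\label{sec:positive}

In this section, we assume (C1)--(C3).
We split $\N$ into its two parity classes $E$ and $E'$, labelled so that $\beta_j$ takes a value $\beta \neq 0$ on $E$.
Its value on $E'$ is denoted by $\beta'$ and may be zero.

\subsection{Choice of the resonant frequencies}

\begin{definition}
Let $K \subset \cK$ be nonempty.
A real sequence $\gamma_j = O(j^{-4})$ is a \emph{scale} for $K$, with \emph{profile} $(b_k)_{k \in K}$, when $|b_k| \lesssim \jb{k}$ and
\begin{align}
\label{eq:scale1}
& |c_j^k| \lesssim \jb{k}^4 \max_{|l-j| \leq k+1} |\gamma_l| && \text{uniformly in } j \in \N, \ k \in K, \\
\label{eq:scale2}
& c_j^k / \gamma_j \to b_k && \text{for each } k \in K, \text{ as } j \to \infty \text{ with } \gamma_j \neq 0.
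\end{align}
\end{definition}

By (C3) and \eqref{eq:scale1}, infinitely many $\gamma_j$ are nonzero.
For $j, J \in \N$, we set
\begin{equation}
\theta_J(j) := \frac{\jb{J}^4}{\jb{j}^4} + \frac{\jb{j}^{1/2}}{\jb{J}^{1/2}} .
\end{equation}

\begin{lemma}
\label{lem:freq}
Let $\gamma$ be a scale for $K$ with profile $b$.
Up to replacing $(\gamma,b)$ with $(-\gamma,-b)$, there exist an integer $C_0 \geq 1$, an infinite set $\cJ \subset \N^*$ and real polynomials $(p_J)_{J \in \cJ}$ with the following properties.
Set $e_j^k := c_j^k \, p_J(-i\lambda_j) \, p_J(i\lambda_j - i\lambda_k)$, which also depends on $J$.
For $J \in \cJ$, $k \in K$, $j \in \N$, $\xi \in \R$ and $w \in C_c^\infty((0,\infty);\R)$,
\begin{gather}
\label{eq:freq-Q}
Q_k(p_J(\partial_t) w) = - \sum_{j \in \N} e_j^k B(w,w;\lambda_k,\lambda_j), \\
\label{eq:freq-bounds}
|p_J(i\xi)| \leq \jb{J}^2 e^{C_0 |\xi|^{1/2}},
\qquad
|e_j^k| \lesssim e^{C_0 k} \theta_J(j), \\
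\label{eq:freq-sum}
\Sigma_J^k := \sum_{j \neq J} |e_j^k| \frac{\jb{\lambda_j}}{|\lambda_j^2 - \lambda_J^2|} \lesssim e^{C_0 k}.
\end{gather}
Moreover, for each $k \in K$, one has $e_J^k \to b_k$ and $\Sigma_J^k \to 0$ as $J \to \infty$ in $\cJ$.
\end{lemma}

\begin{proof}
Call $n \geq 1$ \emph{admissible} when $\gamma_j = O(j^{-4n})$.
The value $n = 1$ is admissible.
By \eqref{eq:scale1} and (C2), if $n$ is admissible and $k \in K$, then $c_j^k = O(j^{-4n})$ and $a_k^1 = \dots = a_k^n = 0$.
There exists $M \geq 1$ such that $M^j \gamma_j$ is unbounded, since otherwise Lemma~\ref{lem:unique} would contradict (C3).
We fix such an $M$ and set
\[
P_n(x) := \prod_{l=1}^n \Big( 1 + \frac{Mx}{l^2} \Big).
\]

\step{1}{Estimates on $P_n$, uniformly in $n$.}
For real $\xi \neq 0$,
\[
\Big| \frac{P_n'(i\xi)}{P_n(i\xi)} \Big| \leq \sum_{l \geq 1} \frac{M}{|l^2 + iM\xi|} \leq \frac{C_M}{|\xi|^{1/2}} .
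\]
The integral of $|\xi|^{-1/2}$ is $O(|j-l|)$ between $\lambda_j$ and $\lambda_l$, and it is $O(k)$ over any segment of length $\lambda_k$.
Hence there is $C_1$, independent of $n$, such that
\begin{gather}
\label{eq:P1}
|P_n(i\xi)| \leq e^{C_1 |\xi|^{1/2}}, \\
\label{eq:P2}
|P_n(-i\lambda_j) P_n(i\lambda_j - i\lambda_k)| \leq e^{C_1 \jb{k}} |P_n(i\lambda_l)|^2 \qquad \text{if } |l-j| \leq k+1.
\end{gather}
For the same reason, for fixed $k$ and uniformly in $n$,
\begin{equation}
\label{eq:P3}
P_n(i\lambda_J - i\lambda_k) / P_n(i\lambda_J) \to 1 \qquad \text{as } J \to \infty.
\end{equation}

\step{2}{Selection of $J$.}
We claim that $\jb{j}^4 |\gamma_j| |P_n(i\lambda_j)|^2$ is unbounded as $j$ ranges over $\N$ and $n$ over the admissible integers.
If there is a largest admissible $n$, this holds because $\gamma_j$ is not $O(j^{-4n-4})$.
Otherwise, take $n = j$ and note that $|P_j(i\lambda_j)| \geq M^j$.

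Given $R \geq 1$, choose an admissible $n$ and $j_0 \in \N$ such that the sequence $d_j := |\gamma_j| |P_n(i\lambda_j)|^2$ satisfies $\jb{j_0}^4 d_{j_0} \geq R$.
Let $\varpi(j) := \min \{ \jb{j}^4, \jb{j_0}^{9/2} \jb{j}^{-1/2} \}$.
Since $d_j$ is bounded, $\varpi(j) d_j$ tends to $0$, and attains its maximum at some index $J$.
Then
\begin{equation}
\label{eq:dJ}
\jb{J}^4 d_J \geq R
\qquad \text{and} \qquad
\forall l \in \N, \quad \frac{d_l}{d_J} \leq \frac{\varpi(J)}{\varpi(l)} \leq \theta_J(l).
\end{equation}
By \eqref{eq:P1}, $J \to \infty$ as $R \to \infty$.
Along a suitable sequence $R \to \infty$, the indices $J$ are positive and increasing, and $\gamma_J$ has a constant sign, which we may assume to be positive.
This defines $\cJ$.
For $J \in \cJ$ and the corresponding $n$, we set $p_J := d_J^{-1/2} P_n$.

\step{3}{Verification of the properties.}
Identity \eqref{eq:freq-Q} follows from Lemma~\ref{lem:ipp}.
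The first bound in \eqref{eq:freq-bounds} follows from \eqref{eq:P1} and \eqref{eq:dJ}.
The second one follows, for $C_0$ large enough, from \eqref{eq:scale1}, \eqref{eq:P2}, \eqref{eq:dJ} and the inequality $\theta_J(l) \leq (k+2)^4 \theta_J(j)$, valid for $|l-j| \leq k+1$.
By \eqref{eq:scale2} and \eqref{eq:P3}, $e_J^k \to b_k$.

We turn to $\Sigma_J^k$.
For $j \leq J/2$, its general term is
\[
\lesssim |e_j^k| \jb{j}^2 \jb{J}^{-4} \lesssim e^{C_0 k} \jb{j}^{-2}.
\]
For fixed $j$ and $k$, this term tends to $0$, since $|e_j^k| \leq C(j,k) / d_J$ by \eqref{eq:P1} and $\jb{J}^4 d_J \to \infty$.
So dominated convergence applies to this part of the sum.
For $j > J/2$, one has $j \geq |j-J|$, and \eqref{eq:gap} shows that the general term is
\[
\lesssim e^{C_0 k} \frac{(j/J)^{1/2}}{j \, |j-J|} \leq e^{C_0 k} J^{-1/2} |j-J|^{-3/2}.
\]
This proves \eqref{eq:freq-sum} and $\Sigma_J^k \to 0$.
\end{proof}

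\subsection{Approximate movement along the lost directions}

Let $\cG$ be the space of the $f \in C_c^\infty(\R;\C)$ such that $\widehat{f}(\xi) = O(e^{-a|\xi|^{1/2}})$ for every $a > 0$.
It is stable under differentiation, conjugation, multiplication by $e^{i\Omega t}$ and convolution with compactly supported integrable functions.
It contains the compactly supported Gevrey functions of order $3/2$, hence nonnegative mollifiers with arbitrarily small support.

\begin{proposition}
\label{p:approx}
Let $\gamma$ be a scale for $K$ with profile $b$, and $K^* := \{ k \in K ;\ b_k \neq 0 \}$.
For every interval $I$, the closure of $\PP_K Q(\cN_I)$ in $X$ contains $Y_{K^*}$.
\end{proposition}

\begin{proof}
We use the notations of Lemma~\ref{lem:freq}.
It suffices to approach, within a given $\delta > 0$, a vector $y = \sum y_k \varphi_k \in Y_{K^*}$ with finitely many nonzero coordinates.

\step{1}{Choice of the parameters.}
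Let $I_0$ be the middle third of $I$.
There are real $f, g \in \cG$, supported in $I_0$, such that
\begin{equation}
\label{eq:fg}
fg = f \qquad \text{and} \qquad \forall k \in K, \quad i b_k \widehat{f}(\lambda_k) = y_k .
\end{equation}
Indeed, let $\rho \in \cG$ be a mollifier with small support, so that $\widehat{\rho}(\lambda_k) \neq 0$ whenever $y_k \neq 0$.
By Proposition~\ref{p:moments}, there is a real $f_0$, supported near the center of $I_0$, whose moments are $y_k / (i b_k \widehat{\rho}(\lambda_k))$ for these $k$ and $0$ for the others.
Take $f := \rho \star f_0$, and for $g$ the convolution of $\rho$ with a suitable indicator function.

We fix $N := 9 C_0$, an integer $D > 9N / |I|$, and $r := 4D + 1$.
Let $\rho_J$ be the convolution of $NJ$ copies of the uniform probability density on $[-\frac{3}{DJ}, \frac{3}{DJ}]$.
Its support lies in $(-|I|/3, |I|/3)$, and
\begin{equation}
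\label{eq:rhoJ}
\widehat{\rho_J}(\xi) = \Big( \frac{\sin(3\xi/(DJ))}{3\xi/(DJ)} \Big)^{NJ}.
\end{equation}
Thus $|\widehat{\rho_J}| \leq 1$, $\widehat{\rho_J} \to 1$ pointwise as $J \to \infty$, and $|\widehat{\rho_J}(\xi)| \leq e^{-NJ}$ for $|\xi| \geq DJ$.

\step{2}{We construct $z_1, \dots, z_r \in \cG$, supported in $I_0$, such that, for every unit vector $\zeta \in \C^r$, the function $z_\zeta := \sum_l \zeta_l z_l$ satisfies}
\begin{equation}
\label{eq:envelopes}
\Big\| y + \sum_{k \in K} b_k \, \widehat{\bar{z}_\zeta' z_\zeta}(\lambda_k) \, \varphi_k \Big\|_X \leq \delta / 2 .
\end{equation}
For $\Omega \geq 1$, set
\[
z_l(t) := \frac{1}{\sqrt{l\Omega}} \Big( \frac{f+g}{2} e^{il\Omega t} + \frac{f-g}{2} e^{-il\Omega t} \Big).
\]
Since $(f+g)^2 - (f-g)^2 = 4f$ and $|\zeta| = 1$, expanding the product gives
\[
\bar{z}_\zeta' z_\zeta = - i f + \Omega^{-1} \phi_0 + \sum_{0 < |q| \leq 2r} \phi_q \, e^{iq\Omega t},
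\]
where the $\phi_q$ remain in a bounded subset of $C_c^\infty(I_0)$ as $\Omega$ and $\zeta$ vary.
There are arbitrarily large $\Omega$ such that $|\lambda_k + q\Omega| \geq \Omega^{1/4}$ for all $k \in \N$ and $0 < |q| \leq 2r$.
Indeed, the excluded values in $[R,2R]$ lie in $O(R^{1/2})$ segments of length $O(R^{1/4})$.
For such $\Omega$, one has $\Omega + \lambda_k \lesssim |\lambda_k + q\Omega|^4$.
By the rapid decay of the $\widehat{\phi_q}$,
\[
\widehat{\bar{z}_\zeta' z_\zeta}(\lambda_k) = - i \widehat{f}(\lambda_k) + O(\Omega^{-1} \jb{k}^{-6}).
\]
As $\jb{k}^s |b_k| \lesssim \jb{k}^4$, \eqref{eq:fg} implies \eqref{eq:envelopes} for $\Omega$ large enough.
From now on, $\Omega$ is fixed, $J \in \cJ$ is large, and the constants are independent of $J$, $\zeta$, $j$ and $k$.

\step{3}{Definition of the control.}
For a unit vector $\zeta$, we set
\begin{equation}
\alpha := \rho_J \star z_\zeta' \in C_c^\infty(I;\C),
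\qquad
u_J := p_J(\partial_t) \big( \alpha e^{-i\lambda_J t} + \bar{\alpha} e^{i\lambda_J t} \big) \in C_c^\infty(I;\R).
\end{equation}
Since $z_l \in \cG$,
\begin{equation}
\label{eq:alpha}
|\widehat{\alpha}(\xi)| + |\widehat{\bar{\alpha}}(\xi)| \lesssim |\widehat{\rho_J}(\xi)| \, e^{-3C_0 |\xi|^{1/2}} .
\end{equation}
Hence, for any pair of functions taken in $\{ \alpha, \bar{\alpha} \}$, the quantity $\Gamma$ of Lemma~\ref{lem:off} satisfies
\begin{equation}
\label{eq:Gamma}
\Gamma(\lambda) \lesssim e^{-2C_0 |\lambda|^{1/2}} \quad (\lambda \in \R),
\qquad
\Gamma(\lambda) \lesssim e^{-NJ} e^{-2C_0 |\lambda|^{1/2}} \quad (|\lambda| \geq 2DJ).
\end{equation}
Here we used $|\xi|^{1/2} + |\lambda - \xi|^{1/2} \geq |\lambda|^{1/2}$ and, in the second case, $\max \{ |\xi|, |\lambda - \xi| \} \geq DJ$.
By \eqref{eq:freq-Q}, for $k \in K$, one has $-Q_k(u_J) = H^k + R_-^k + R_+^k$, where
\begin{align*}
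H^k & := \sum_j e_j^k \big( B(\bar{\alpha},\alpha;\lambda_k,\lambda_j - \lambda_J) + B(\alpha,\bar{\alpha};\lambda_k,\lambda_j + \lambda_J) \big), \\
R_-^k & := \sum_j e_j^k B(\alpha,\alpha;\lambda_k - 2\lambda_J,\lambda_j - \lambda_J), \qquad
R_+^k := \sum_j e_j^k B(\bar{\alpha},\bar{\alpha};\lambda_k + 2\lambda_J,\lambda_j + \lambda_J).
\end{align*}
These series converge absolutely by Lemma~\ref{lem:off}.
Indeed, $\theta_J(j) \leq \jb{J}^4 + \jb{j-J}^{1/2}$ and $|\lambda_j \pm \lambda_J| \geq (j-J)^2$, so that
\begin{equation}
\label{eq:crude}
\sum_j |e_j^k| \jb{\lambda_j \pm \lambda_J}^{-1} \lesssim e^{C_0 k} J^4 .
\end{equation}
We now choose the unit vector $\zeta = \zeta^J$ so that
\begin{align}
\label{eq:kill1}
\widehat{\alpha}(\lambda_j - \lambda_J) & = 0 && \text{for all } j \in \N \text{ with } |\lambda_j - \lambda_J| < DJ, \\
\label{eq:kill2}
R_-^k & = 0 && \text{for all } k \in K \text{ with } |\lambda_k - 2\lambda_J| < 2DJ.
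\end{align}
By \eqref{eq:gap}, there are at most $2D-1$ equations of the first kind.
For large $J$, the indices in \eqref{eq:kill2} exceed $J$, so there are at most $2D+1$ equations of the second kind.
Each equation is a homogeneous polynomial equation in $\zeta$, of degree $1$ or $2$, which does not involve $\bar{\zeta}$.
Fewer than $r$ such equations always have a common nonzero solution in $\C^r$ (see \cite[Theorem I.7.2]{Hartshorne}), so $\zeta^J$ exists.
After extraction, $\zeta^J$ converges to a unit vector $\zeta^\infty$, and we set $z := z_{\zeta^\infty}$.

\step{4}{Limit of the main term.}
Let $j \neq J$ and $\omega_\pm := \lambda_j \pm \lambda_J$.
By Lemma~\ref{lem:off}, the factor of $e_j^k$ in $H^k$ equals
\[
\frac{\widehat{|\alpha|^2}(\lambda_k)}{i} \Big( \frac{1}{\omega_-} + \frac{1}{\omega_+} \Big) + O \Big( \frac{\Gamma(\lambda_k)}{\omega_-^2} \Big).
\]
Now $\omega_-^{-1} + \omega_+^{-1} = 2\lambda_j / (\lambda_j^2 - \lambda_J^2)$.
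Also, $\omega_-^{-2} \leq (1 + 2\lambda_j) / |\lambda_j^2 - \lambda_J^2|$, because $\omega_+ \leq |\omega_-| + 2\lambda_j$ and $|\omega_-| \geq 1$.
Using \eqref{eq:Gamma}, and the first bound of Lemma~\ref{lem:off} for the term $B(\alpha,\bar{\alpha};\lambda_k,2\lambda_J)$, we obtain
\begin{equation}
\big| H^k - e_J^k B(\bar{\alpha},\alpha;\lambda_k,0) \big| \lesssim e^{-2C_0 k} \big( \Sigma_J^k + e^{C_0 k} J^{-2} \big).
\end{equation}
Since $\alpha \to z'$ in $L^2(I)$, $B(\bar{\alpha},\alpha;\lambda_k,0)$ tends to $\widehat{\bar{z}' z}(\lambda_k)$.
It is moreover $\lesssim e^{-2C_0 k}$.
By Lemma~\ref{lem:freq}, $|H^k| \lesssim e^{-C_0 k}$ and $H^k \to b_k \widehat{\bar{z}' z}(\lambda_k)$ for each $k \in K$.

\step{5}{Estimate of the terms of frequency $2\lambda_J$.}
Let $\lambda := \lambda_k \pm 2\lambda_J$.
By \eqref{eq:kill2}, for large $J$, either $R_\pm^k = 0$ or $|\lambda| \geq 2DJ$.
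Moreover $k \leq \lambda_k^{1/2} / \pi \leq |\lambda|^{1/2} + 2\jb{J}$.
Thus \eqref{eq:Gamma} and \eqref{eq:crude} give
\[
|R_\pm^k| \lesssim e^{C_0 k} J^4 e^{-NJ} e^{-2C_0 k} e^{4C_0 J} = e^{-C_0 k} J^4 e^{-5C_0 J}.
\]
Together with Step 4 and dominated convergence, this proves that
\begin{equation}
\label{eq:limit}
\PP_K Q(u_J) \to - \sum_{k \in K} b_k \widehat{\bar{z}' z}(\lambda_k) \varphi_k \qquad \text{in } X .
\end{equation}

\step{6}{Correction of the moments.}
By \eqref{eq:freq-bounds} and $\lambda_J^{1/2} \leq \pi \jb{J}$,
\[
|\widehat{u_J}(\xi)| \lesssim e^{4C_0 J} \Big( e^{C_0 |\xi - \lambda_J|^{1/2}} |\widehat{\alpha}(\xi - \lambda_J)| + e^{C_0 |\xi + \lambda_J|^{1/2}} |\widehat{\bar{\alpha}}(\xi + \lambda_J)| \Big).
\]
By \eqref{eq:alpha}, $\|u_J\|_{L^2} \lesssim e^{4C_0 J}$.
At $\xi = \lambda_j$, each of the two Fourier transforms either vanishes, by \eqref{eq:kill1}, or is evaluated at a point of modulus at least $DJ$.
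Hence $\|\cM u_J\|_{\ell^2} \lesssim e^{(4C_0 - N)J} = e^{-5C_0 J}$.
The control $\tilde{u}_J := u_J - \cM_I^{-1} \cM u_J$ belongs to $\cN_I$.
Since $Q$ is a bounded quadratic map from $L^2(I)$ to $X$, we get $\|Q(\tilde{u}_J) - Q(u_J)\|_X \lesssim e^{-C_0 J}$.
By \eqref{eq:envelopes} and \eqref{eq:limit}, $\|\PP_K Q(\tilde{u}_J) - y\|_X \leq \delta$ for $J$ large enough.
\end{proof}

From now on, $T > 0$ is fixed and $\Ran L$ denotes $L(L^2((0,T);\R))$.

\begin{corollary}
\label{cor:dense}
For every interval $I$, the set $Q(\cN_I) + \Ran L$ is dense in $Y$.
\end{corollary}

\begin{proof}
By Proposition~\ref{p:moments}, $\Ran L$ is dense in $Y_{\N \setminus \cK}$.
It thus suffices to prove that $\PP_\cK Q(\cN_I)$ is dense in $Y_\cK$, and we may assume $\cK \neq \emptyset$.
Let $\cK_0$ and $\cK_1$ be the sets of even and odd elements of $\cK$.
By \eqref{eq:mujk}, $|c_j^k| \leq \sum_{l \in \Lambda(j,k)} |m_j m_l|$.
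This sum has at most $\jb{k}$ terms, and for each of them the ratios $\jb{j}/\jb{l}$ and $\jb{l}/\jb{j}$ are at most $\jb{k}$.
Together with $|m_j| \lesssim \jb{j}^{-s}$ and \eqref{eq:asympt}, this provides two scales.
\begin{itemize}
\item The sequence $\gamma_j := \jb{j}^{-2s} \mathbf{1}_E(j)$ is a scale for $\cK$.
Its profile is $b_k = \kappa_0 \kappa_k \beta^2 \neq 0$ on $\cK_0$ and $b_k = \kappa_0 \kappa_k \beta \beta'$ on $\cK_1$.
\item If $\cK_1 \neq \emptyset$, the sequence $\gamma_j := \jb{j}^{-s} m_j \mathbf{1}_{E'}(j)$ is a scale for $\cK_1$, with profile $b_k = \kappa_k \beta \neq 0$.
Indeed, for odd $k$ and $l \in \Lambda(j,k)$, one of $j$ and $l$ lies in $E'$, so $|m_j m_l| \lesssim \jb{k}^s \max \{ |\gamma_j|, |\gamma_l| \}$.
\end{itemize}
Let $y \in Y_\cK$, $\delta > 0$, and let $I', I'' \subset I$ be disjoint intervals.
By Proposition~\ref{p:approx} with the second scale, there is $u \in \cN_{I'}$ such that $\|\PP_{\cK_1}(Q(u) - y)\|_X \leq \delta$ (take $u = 0$ if $\cK_1 = \emptyset$).
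With the first scale, there is $v \in \cN_{I''}$ such that $\|\PP_\cK Q(v) - \PP_{\cK_0}(y - Q(u))\|_X \leq \delta$.
By Lemma~\ref{lem:concat}, $\|\PP_\cK Q(u+v) - y\|_X \leq 2\delta$.
\end{proof}

\subsection{Exact movement up to a finite codimension}

\begin{proposition}
\label{p:codim}
For every interval $I$, there exists $u \in \cN_I$ such that $Z := DQ(u) \cN_I + \Ran L$ is a closed subspace of $Y$ of finite codimension.
\end{proposition}

\begin{proof}
The space $Z$ is the range of a bounded operator between Hilbert spaces, so it is closed as soon as its codimension is finite.
By \eqref{eq:asympt} and Proposition~\ref{p:moments}, $\Ran L$ contains $Y_{\{ j \geq j_0 ;\ \beta_j \neq 0 \}}$ for some $j_0$.
If $\beta' \neq 0$, we can take $u = 0$.
We now assume that $\beta' = 0$ and set $S := E' \setminus \{0\}$.
It suffices to find $u \in \cN_I$ such that $\PP_S DQ(u) \cN_I$ has finite codimension in $Y_S$.

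\step{1}{Choice of $u$.}
The space $\cN_I$ contains a nonzero $u \in C_c^\infty(I)$.
To see this, add two controls with opposite nonzero moment sequences, supported in disjoint compact subintervals of $I$, and mollify.
Let $\ell$ be the common value of the forms $\ell_k$ for $k \in E'$, and $g(t) := i \ell(\psi_1(t;u))$.
By \eqref{eq:ell}, $\ell(\varphi_j)$ equals $\kappa_j \beta$ for odd $j$ and $0$ for even $j$.
So, by \eqref{eq:psi1},
\[
g = u \star h, \qquad \text{where} \qquad h(\sigma) := - \beta \, \mathbf{1}_{\sigma > 0} \sum_{j \text{ odd}} \kappa_j m_j e^{-i\lambda_j \sigma}.
\]
This series converges absolutely, so $g$ is smooth.
Some $m_j$ with $j$ odd is nonzero.
Otherwise, we would have $1 \in \cK$ and $c_j^1 = 0$ for all $j$ by \eqref{eq:mujk}, contradicting (C3).
Thus $h \neq 0$.
In the half-plane $\Im \xi > 0$, $\widehat{g} = \widehat{u} \, \widehat{h}$ is a product of two nonzero holomorphic functions, so $g \neq 0$.
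As $g$ vanishes outside $I$, it is not constant on $I$.
We can therefore fix $\chi \in C_c^\infty(I;\C)$ such that
\begin{equation}
\label{eq:chi}
\int \chi = 0 \qquad \text{and} \qquad \int g\chi = 1 .
\end{equation}

\step{2}{We prove that, for $k \in S$ and $v \in L^2(I;\R)$,}
\begin{equation}
\label{eq:DQ}
\big| \jb{k}^s DQ_k(u) v - \widehat{gv}(\lambda_k) \big| \leq \eps_k \|v\|_{L^2}, \qquad \text{where } (\eps_k) \in \ell^2(S).
\end{equation}
By \eqref{eq:LQ} and \eqref{eq:Qk},
\[
DQ_k(u) v = i \int v(t) e^{i\lambda_k t} \jb{\mu \psi_1(t;u), \varphi_k} \dd t - \sum_{j \in \N} c_j^k B(u,v;\lambda_k,\lambda_j).
\]
After multiplication by $\jb{k}^s$, the first term equals $\widehat{gv}(\lambda_k)$ up to an error of the claimed form.
This follows from \eqref{eq:ell}, applied to $f = \psi_1(t;u)$ and integrated over $I$.
For the second term, an integration by parts in $\int_\tau^\infty u(t) e^{i(\lambda_k - \lambda_j)t} \dd t$ gives $|B(u,v;\lambda_k,\lambda_j)| \lesssim \jb{\lambda_k - \lambda_j}^{-1} \|v\|_{L^2}$.
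By \eqref{eq:gap}, \eqref{eq:mujk} and $s \leq 3$,
\[
\jb{k}^s \sum_j \frac{|c_j^k|}{\jb{\lambda_k - \lambda_j}}
\lesssim \jb{k}^s |m_k| + \jb{k}^{s-1} \sum_{j \neq k} \frac{1}{\jb{j}^s \jb{j-k}^3}
\lesssim \jb{k}^s |m_k| + \frac{1}{\jb{k}} .
\]
This belongs to $\ell^2(S)$ by \eqref{eq:asympt}, since $\beta' = 0$.

\step{3}{A right inverse modulo compact operators.}
For $d \in \ell^2(S)$, let
\[
Vd := 2 \Re \Big( \chi(t) \sum_{k \in S} d_k e^{-i\lambda_k t} \Big).
\]
By duality with Proposition~\ref{p:moments}, $V$ is bounded from $\ell^2(S)$ to $L^2(I;\R)$.
For $\phi \in \{1, g\}$ and $j \in \N$,
\[
\widehat{\phi \, Vd}(\lambda_j) = \sum_{k \in S} \Big( d_k \, \widehat{\phi\chi}(\lambda_j - \lambda_k) + \bar{d}_k \, \widehat{\phi\bar{\chi}}(\lambda_j + \lambda_k) \Big).
\]
Apart from the diagonal terms $\widehat{\phi\chi}(0)$, these coefficients are square-summable in $(j,k)$, by \eqref{eq:gap} and the smoothness of $\phi$ and $\chi$.
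In view of \eqref{eq:chi}, $\cM V$ is compact, and $d \mapsto (\widehat{g \, Vd}(\lambda_k))_{k \in S}$ is a compact perturbation of the identity.
The operator $\tilde{V} := V - \cM_I^{-1} \cM V$ takes values in $\cN_I$ and differs from $V$ by a compact operator.
By \eqref{eq:DQ}, the $\R$-linear map $d \mapsto (\jb{k}^s DQ_k(u) \tilde{V} d)_{k \in S}$ is a compact perturbation of the identity of $\ell^2(S)$.
Its range thus has finite codimension.
\end{proof}

\subsection{Time concatenation and regular zeros}

We consider the smooth map
\begin{equation}
G : \cN_{(0,T)} \times L^2((0,T);\R) \to Y, \qquad G(u,w) := Q(u) + Lw .
\end{equation}

\begin{proposition}
\label{p:zero}
There exists $(u_*, w_*)$ such that $G(u_*,w_*) = 0$ and $DG(u_*,w_*)$ is onto.
\end{proposition}

\begin{proof}
We use one third of the time for each of three tasks.

First, let $u^0 \in \cN_{(0,T/3)}$ and $Z$ be given by Proposition~\ref{p:codim}, and let $n$ be the codimension of $Z$.

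Second, take disjoint intervals $I_1, \dots, I_n \subset (T/3, 2T/3)$.
By Corollary~\ref{cor:dense}, no proper closed subspace of $Y$ contains both $\Ran L$ and $Q(\cN_{I_l})$.
So we can choose inductively $u^l \in \cN_{I_l}$ such that $Q(u^1), \dots, Q(u^n)$ span a complement of $Z$.
Let $\tilde{u} := u^0 + \dots + u^n$.
By Lemma~\ref{lem:concat}, $DQ(\tilde{u})$ coincides with $DQ(u^0)$ on $\cN_{(0,T/3)}$, and $DQ(\tilde{u}) u^l = 2 Q(u^l)$.
Hence the restriction of $G$ to $\cN_{(0,2T/3)} \times L^2$ has a surjective differential at $(\tilde{u}, 0)$.
This persists on an open neighborhood $U$ of $(\tilde{u},0)$ in that space, and $G(U)$ is a nonempty open subset of $Y$.

Third, by Corollary~\ref{cor:dense}, there are $u'' \in \cN_{(2T/3,T)}$ and $w''$ such that $-G(u'',w'') = G(u',w')$ for some $(u',w') \in U$.
Set $(u_*,w_*) := (u' + u'', w' + w'')$.
By Lemma~\ref{lem:concat}, $G(u_*,w_*) = 0$, and $DQ(u_*)$ coincides with $DQ(u')$ on $\cN_{(0,2T/3)}$.
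Thus $DG(u_*,w_*)$ is onto.
\end{proof}

\subsection{Nonlinear control and cost estimate}

\begin{proof}[End of the proof of Theorem~\ref{thm:classification}]
Let $S$ be as in the statement.
By Proposition~\ref{p:moments}, there is a bounded $\R$-linear map $L_S^{-1} : Y_S \to L^2((0,T);\R)$ such that $L L_S^{-1} = \mathrm{Id}$.
Let $\Pi f := f - (\Re \jb{f,\varphi_0}) \varphi_0$.
For $(u,w) \in \cN_{(0,T)} \times L^2$ and parameters $(\eps, y', y'') \in \R \times Y_S \times Y$, we set
\[
\Phi(u,w;\eps,y',y'') := Lw + \sum_{n \geq 2} \eps^{n-2} \, \Pi F_n(u + L_S^{-1} y' + \eps w) - y'' .
\]
By \eqref{eq:series}, $\Phi$ is of class $C^1$ near $(u_*,w_*;0,0,0)$, with values in $Y$.
Since $Lu = 0$,
\begin{equation}
\label{eq:Phi}
\Pi F \big( \eps u + \eps L_S^{-1} y' + \eps^2 w \big) = \eps y' + \eps^2 y'' + \eps^2 \Phi(u,w;\eps,y',y'').
\end{equation}
Moreover, $\Phi(\cdot,\cdot;0,0,0) = G$.
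We apply the implicit function theorem on the orthogonal complement of $\ker DG(u_*,w_*)$.
It provides $\rho > 0$ such that, whenever $|\eps|, \|y'\|_X, \|y''\|_X \leq \rho$, the map $\Phi(\cdot,\cdot;\eps,y',y'')$ has a zero within distance $1$ of $(u_*,w_*)$.

Let $\psi^* \in X \cap \sphere$ be close to $\varphi_0$.
If $\psi^* = \varphi_0$, the null control works.
Otherwise, set
\[
y := \Pi e^{iTA} \psi^*, \qquad
\eps := \frac{\|\PP_S y\|_X}{\rho} + \Big( \frac{\|\PP_{\N \setminus S} y\|_X}{\rho} \Big)^{1/2}, \qquad
y' := \frac{\PP_S y}{\eps}, \qquad
y'' := \frac{\PP_{\N \setminus S} y}{\eps^2}.
\]
By \eqref{eq:Phi}, there is a control $v$ such that $\|v\|_{L^2} \leq C_{T,S} \, \eps$ and $\Pi F(v) = \Pi e^{iTA} \psi^*$.
The map $\Pi$ is injective on $\{ f \in \sphere ;\ \Re \jb{f,\varphi_0} > 0 \}$, so $F(v) = e^{iTA} \psi^*$, that is, $\psi(T) = \psi^*$.
This proves \eqref{eq:cost}, and the choice $S = \emptyset$ gives the square-root cost.
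\end{proof}

\section{Consequences}
\label{sec:consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition \eqref{eq:criterion} is necessary by Lemma~\ref{lem:BMS}, Proposition~\ref{p:known} and the formula for $a_k^1$ in Lemma~\ref{lem:coef}.

Conversely, assume \eqref{eq:criterion}.
Then (C1) holds, and we define $E$, $E'$ and $\beta \neq 0$ as in Section~\ref{sec:positive}.
Let $k \in \cK$.
If $k$ is even, then $\jb{j}^{2s} c_j^k \to \kappa_0 \kappa_k \beta^2 \neq 0$ along $E$, by \eqref{eq:asympt}.
If $k$ is odd, then (b) fails, so (c) holds, because (a) implies (c).
In this case, \eqref{eq:asympt} gives $c_j^k = (\kappa_k \beta + o(1)) \jb{j}^{-s} m_j$ along $E'$.
In both cases, $j^8 c_j^k$ is unbounded.
Hence (C3) holds, and (C2) reduces to $a_k^1 = 0$, which is part of \eqref{eq:criterion}.
By Theorem~\ref{thm:classification}, the system is STLC with square-root cost.
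\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:field}]
For $\mu(x) = x$, one has $m_0 = \frac12$ and, for $j \geq 1$,
\[
m_j = \sqrt{2} \, \frac{(-1)^j - 1}{\pi^2 j^2} \quad \text{in (N)},
\qquad
m_j = \frac{(-1)^j - 1}{\pi^2} \Big( \frac{1}{j^2} - \frac{1}{(j+2)^2} \Big) \quad \text{in (D)}.
\]
So $\cK = \{2, 4, 6, \dots\}$ and (b) holds.
Since $\mu' = 1$ and $\jb{\varphi_0, \varphi_k} = 0$ for $k \geq 1$, condition \eqref{eq:criterion} holds.
The previous proof gives STLC with square-root cost.

If $\psi$ solves \eqref{eq:psi} with $\mu(x) = x$, then $\exp(-\frac{i}{2} \int_0^t u) \, \psi(t)$ solves it with $\mu(x) = x - \frac12$.
The second claim follows, with $\vartheta := -\frac12 \int_0^T u$.
\end{proof}

\end{document}
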